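\documentclass{amsart}
\usepackage[top=1.0in, bottom=1.0in, left=1.1in, right=1in]{geometry}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Th}{Th}

\newcommand{\iso}{\cong}
\renewcommand{\to}{\longrightarrow}
\newcommand{\mC}{\mathbb C}
\newcommand{\mP}{\mathbb P}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\bMU}{\mathbf{MU}}
\newcommand{\bMUP}{\mathbf{MUP}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fp}{\mathfrak p}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rk}[equation]{Remark}
\newtheorem{eg}[equation]{Example}
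\newtheorem{con}[equation]{Construction}

\begin{document}

\title{A nonabelian Quillen theorem for equivariant bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define equivariant formal group laws for all compact Lie groups $G$, and we show that they
classify the ring homomorphisms from the homotopical bordism ring $\bMU_G^*$
to absolutely integrally closed domains.
This determines the prime spectrum of $\bMU^*_G$, and it yields an algebraic model for the ring
up to $F$-isomorphism. We also calculate the exact image of the geometric fixed point homomorphism,
and we prove that $\bMU_H^*$ is integral over $\bMU_G^*$ for every closed subgroup $H$.
\end{abstract}

\maketitle

\section*{Introduction}

Quillen \cite{quillen:formal_group} identified the complex cobordism ring with the Lazard ring $L$,
the ground ring of the universal formal group law. A central problem of equivariant homotopy theory
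is to find a similar description of the coefficients $\bMU_G^*$ of
tom Dieck's homotopical bordism theory \cite{tomDieck}, for a compact Lie group $G$.

The problem is solved when the group is abelian. Cole, Greenlees and Kriz \cite{CGK:fgl}
introduced equivariant formal group laws for abelian compact Lie groups $A$,
and Greenlees \cite{greenlees:fgl} conjectured that $\bMU_A^*$ is the associated Lazard ring $L_A$.
Hanke and Wiemeler \cite{hanke-wiemeler} confirmed this for the group of order two,
and Hausmann \cite{hausmann} proved it in general. Hausmann's theorem underlies the description of
the invariant prime ideals in \cite{hausmann-meier}.

For nonabelian groups, the general structure results mostly concern the vicinity of the augmentation ideal.
Greenlees--May \cite{greenlees-may} and La Vecchia \cite{lavecchia} identified the derived completion there.
Schwede \cite{schwede:chern} showed that the augmentation ideal of $\bMU^*_{U(m)}$
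is generated by a regular sequence of Chern classes, and that the completion is a power series ring.
He also observed that completion loses information, and that some Chern classes are zero-divisors.
The uncompleted ring has been calculated in individual cases, such as the symmetric group $\Sigma_3$ \cite{hu-kriz-lu},
and S.~Kriz \cite{kriz} found finite groups for which it is not a free $\bMU^*$-module
on generators of even degree.
Burklund, Hausmann, Levy and Meier \cite{BHLM} recently pointed out that there is
neither a theory of equivariant formal groups nor an analog of Hausmann's theorem for a general finite group.
This paper supplies both, for all compact Lie groups, at a level of precision that ignores nilpotent classes.

The definition is short. A {\em primitive $K$-law}, for a compact Lie group $K$,
is an equivariant formal group law for the abelianization of $K$, together with an invertible
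function on it for each irreducible $K$-representation of dimension at least two.
Twisting a representation by a character must correspond to translating its function.
The law is {\em regular} if the Euler classes of nontrivial characters are non zero-divisors.
A {\em $G$-equivariant formal group law} over an integral domain is a $G$-conjugacy class of pairs
consisting of a closed subgroup $K$ and a regular primitive $K$-law.
We recall that a domain is {\em absolutely integrally closed} if every monic polynomial over it splits into linear factors.
Examples are algebraically closed fields and their valuation rings,
and every domain has an integral extension of this kind.

Our main result is as follows.\smallskip

{\bf Theorem.} {\em Let $G$ be a compact Lie group.
  \begin{enumerate}[\em (i)]
  \item The image of the geometric fixed point homomorphism on $\bMU_G^*$
    is the ground ring $\Lambda(G)$ of the universal regular primitive $G$-law.
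  \item For every closed subgroup $H$ of $G$, the ring $\bMU_H^*$ is integral over $\bMU_G^*$.
  \item For every absolutely integrally closed domain $k$, ring homomorphisms $\bMU_G^*\to k$
    are in bijection with $G$-equivariant formal group laws over $k$.
  \item The geometric fixed point maps define a ring homomorphism
    \[ \bMU_G^*\ \to\ C(G)\ \subset\ {\prod}_{K\leq G}\ \Lambda(K) \]
    to the subring specified in Definition \ref{def:C}.
    Its kernel consists of nilpotent elements, and every element of $C(G)$ has a power in its image.
  \end{enumerate}
}

These statements are proved in Theorems \ref{thm:image}, \ref{thm:integral}, \ref{thm:universal} and \ref{thm:F-iso}.
The rings $\Lambda(K)$ and $C(G)$ are defined without reference to bordism.
Part (i) is an exact calculation: $\Lambda(G)$ is an explicit localized polynomial ring over a quotient of the
Lazard ring of the abelianization. Parts (iii) and (iv) say nothing about the structure of the nilradical,
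and we do not bound the exponents in (iv).
As an application we show that the minimal primes of $\bMU_G^*$ correspond to
the conjugacy classes of subgroups with finite Weyl group.
For $m\geq 2$, the spectrum of $\bMU_{U(m)}^*$ thus has infinitely many irreducible components;
only one of them is visible in Schwede's completion, see Example \ref{eg:unitary}.

The models for parts (ii) to (iv) are Segal's work on the representation ring \cite{segal}
and Quillen's stratification theorem \cite{quillen:spectrum}.
The $F$-isomorphism theorems of Mathew, Naumann and Noel \cite{MNN} reduce many theories to abelian subgroups;
this is impossible for $\bMU_G$, all of whose geometric fixed points are nontrivial.
Our answer involves abelian {\em subquotients} instead, as does the description of periodic self maps
for finite groups in \cite{BHLM}.
The use of multiplicative norms in Section \ref{sec:universal} goes back to Evens and to
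Quillen--Venkov \cite{quillen-venkov}; for $\bMU$, these norms are due to Greenlees and May \cite{greenlees-may}.

\section{Primitive formal group laws}

In this section we define equivariant formal group laws for nonabelian groups, see Definition \ref{def:law},
and we construct the rings $\Lambda(K)$. The key algebraic fact is Proposition \ref{prop:flat},
which says that invariant units are locally norms.
Throughout the paper, subgroups are closed, representations are complex and finite-dimensional,
and ring homomorphisms need not respect gradings.

We begin with the abelian case; see \cite{CGK:fgl} or \cite[Section 2]{hausmann-meier} for the following facts.
We let $A$ be an abelian compact Lie group, with character group $A^*$ and trivial character $\epsilon$.
An $A$-equivariant formal group law over a commutative ring $k$ has a complete $k$-algebra $R$ of functions,
evaluation maps $\theta_\chi:R\to k$ for $\chi\in A^*$, and a coordinate $y\in R$.
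The group $A^*$ acts on $R$ by translations $l_\chi$, with $\theta_\psi\circ l_\chi=\theta_{\psi\chi}$.
The function $y(\chi)=l_\chi(y)$ is a non zero-divisor that generates the kernel of $\theta_{\chi^{-1}}$.
The Euler class of $\chi$ is $e_\chi=\theta_\chi(y)$.
A {\em flag} is a sequence $\chi_1,\chi_2,\dots$ in which every character occurs infinitely often.
Given a flag, every function has a unique expansion
\[ {\sum}_{n\geq 0}\ c_n\cdot y(\chi_1)\cdots y(\chi_n) \]
with coefficients $c_n\in k$. A function is a unit if and only if all its values under the maps $\theta_\chi$ are units.
The completion of $R$ at $y$ is a power series ring $k[[x]]$, which carries the underlying formal group law.

If $e_\chi=0$, then $l_\chi$ is the identity; the characters with this property form a subgroup $Z$ of $A^*$.
If all remaining Euler classes are invertible, for example if $k$ is a field, then
\begin{equation}\label{eq:product}
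  R\ \iso\ {\prod}_{A^*/Z}\ k[[x]]\ ,
\end{equation}
and $A^*/Z$ permutes the factors simply transitively.
In particular, a law in which $e_\chi$ is invertible for all $\chi\ne\epsilon$ amounts to
an ordinary formal group law and one invertible power series for each nontrivial character.
So the localization $L_A[e^{-1}]$ of the equivariant Lazard ring at these Euler classes is a domain.
We write $\bar L_A$ for the image of $L_A$ in $L_A[e^{-1}]$.

\begin{defn}\label{def:law}
  Let $K$ be a compact Lie group with commutator subgroup $K'$, and let $A=K/K'$.
  A {\em primitive $K$-law} over $k$ is an $A$-equivariant formal group law over $k$,
  together with functions $y(V)\in R$ for all isomorphism classes of $K$-representations $V$, such that
  \begin{enumerate}[(a)]
  \item $y(\epsilon)=y$ and $y(V\oplus W)=y(V)\cdot y(W)$,
  \item $y(V\otimes\chi)=l_\chi(y(V))$ for all $\chi\in A^*$, and
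  \item $y(U)$ is a unit whenever $U$ is irreducible of dimension at least two.
  \end{enumerate}
  We set $e_V=\theta_\epsilon(y(V))$. The law is {\em regular} if $e_\chi$ is a non zero-divisor for all $\chi\neq\epsilon$.
  For a compact Lie group $G$, a {\em $G$-equivariant formal group law} over a domain $k$
  is a $G$-conjugacy class of pairs consisting of a subgroup $K$ and a regular primitive $K$-law over $k$.
\end{defn}

For abelian $G$ this agrees with the usual notion: a law over a domain comes
from a unique regular law for the subgroup on which all characters in $Z$ are trivial.

The group $A^*$ acts by twisting on the irreducible $K$-representations of dimension at least two.
We choose a set $\cI$ of orbit representatives, and we write $S_U$ for the stabilizer of $U\in\cI$.
This group is finite because its elements occur in $\End(U)$.
A primitive $K$-law is the same as an $A$-equivariant formal group law
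with an $S_U$-invariant unit $y(U)$ for every $U\in\cI$.
For a finite subgroup $S$ of $A^*$ and a fixed flag we set
\[ w_n^S\ =\ {\prod}_{j=1}^n\ {\prod}_{s\in S}\ y(\chi_j s)\ .\]

\begin{prop}\label{prop:invariants}
  Suppose that $e_s$ is a non zero-divisor in $k$ for all $s\in S\setminus\{\epsilon\}$.
  Then every $S$-invariant function has a unique expansion $\sum_{n\geq 0}a_n w_n^S$ with $a_n\in k$.
\end{prop}
\begin{proof}
  The functions $w_n^S$ are invariant, and they belong to the basis associated to another flag; this gives uniqueness.
  Let $f$ be invariant, and let $a_0$ be its value at $\chi_1^{-1}$.
  Then $f-a_0$ vanishes at $(\chi_1s)^{-1}$ for all $s\in S$.
  For $s'\ne s$, the value of $y(\chi_1s')$ at this point is the non zero-divisor $e_{s's^{-1}}$.
  So we can divide by the functions $y(\chi_1 s)$ one after the other, and $f=a_0+w_1^S f_1$.
  Since $w_1^S$ is an invariant non zero-divisor, $f_1$ is again invariant. Now we repeat with $f_1$ and $\chi_2$, and so on.
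\end{proof}

\begin{con}\label{con:Lambda}
  We let $a_{U,n}$ be variables, for $U\in\cI$ and $n\geq 0$, and we put $y(U)=\sum_n a_{U,n}w_n^{S_U}$.
  Each value $\theta_\chi(y(U))$ is a nonzero linear form in finitely many of the variables. We define a domain by
  \[ \Lambda(K)\ =\ \bar L_A[a_{U,n}\ :\ U\in\cI,\ n\geq 0]\,[\theta_\chi(y(U))^{-1}\ :\ U\in\cI,\ \chi\in A^*]\ .\]
  It carries a regular primitive $K$-law. By Proposition \ref{prop:invariants},
  regular primitive $K$-laws over $k$ correspond to the homomorphisms $\Lambda(K)\to k$
  that take all $e_\chi$ with $\chi\ne\epsilon$ to non zero-divisors.

  We write $y_V(x)\in k[[x]]$ for the image of $y(V)$.
  By \eqref{eq:product}, a primitive $K$-law with invertible Euler classes is the same as a formal group law
  and invertible series $y_U(x)=\sum_i b_{U,i}x^i$ for all nontrivial irreducible representations $U$. Hence
  \[ \Lambda(K)\ \subset\ \Lambda(K)[e^{-1}]\ =\ F(K)\ :=\ L[b_{U,0}^{\pm 1},b_{U,1},b_{U,2},\dots\ :\ U\ne\epsilon\text{ irreducible}]\ .\]
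  The universal property shows that the subring $\Lambda(K)$ is generated by $\bar L_A$, the inverses $e_U^{-1}$,
  and the coefficients of the functions $y(U)$ with respect to any flag;
  here $U$ runs through the irreducible representations of dimension at least two.
\end{con}

\begin{prop}\label{prop:characteristic}
  Let $\bar L_A\to k$ be a homomorphism to a field, and let $Z$ be the group of characters whose Euler classes vanish in $k$.
  Then $Z$ is torsion free if $k$ has characteristic $0$, and its torsion subgroup is a $p$-group if $k$ has characteristic $p$.
\end{prop}
\begin{proof}
  Let $\chi\in Z$ have prime order $q$, and let $e\in L_{U(1)}$ be the Euler class of the identity character.
  We have $L_{U(1)}/(e)=L$, and the $q$-series starts with $qx$. So the Euler class of the $q$-th power of the identity
  is $e\cdot u$ with $u\equiv q$ modulo $e$.
  Pulling back along $\chi$ gives $e_\chi\cdot\chi^*(u)=0$. Thus $\chi^*(u)=0$ in the domain $\bar L_A$, and $q=0$ in $k$.
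\end{proof}

We let $P$ be the $L_A$-algebra that classifies families of arbitrary units $g_U\in R$, indexed by $U\in\cI$.
It is a localization of the polynomial algebra on the coefficients of the $g_U$, and hence flat over $L_A$.
We set $\bar P=P\otimes_{L_A}\bar L_A$, a subring of $P[e^{-1}]$. The formula
\[ y(U)\ =\ {\prod}_{s\in S_U}\ l_s(g_U) \]
defines a regular primitive $K$-law over $\bar P$, and so a homomorphism $\nu:\Lambda(K)\to\bar P$.

\begin{prop}\label{prop:flat}
  The homomorphism $\nu:\Lambda(K)\to\bar P$ is faithfully flat.
\end{prop}
\begin{proof}
  The map is a tensor product over $\bar L_A$ of one map for each $U\in\cI$, so we fix $U$ and write $S=S_U$ and $w_n=w_n^S$.
  Over $\bar L_A$, the algebras $R/(w_n)$ and $R^S/(w_n)$ are free of ranks $n|S|$ and $n$.
  Their unit groups $\mathbb G_n$ and $\mathbb H_n$ are smooth affine group schemes.
  Proposition \ref{prop:invariants}, applied over a polynomial ring,
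  shows that $g\mapsto\prod_s l_s(g)$ defines a homomorphism $\mathbb G_n\to\mathbb H_n$.
  Our map is the colimit of the induced maps of coordinate rings, so it suffices to show that these are faithfully flat.
  A surjective homomorphism of smooth algebraic groups over a field is faithfully flat.
  By the fiberwise flatness criterion \cite[11.3.10]{EGA}, it remains to show that
  $\mathbb G_n(k)\to\mathbb H_n(k)$ is surjective for every algebraically closed field $k$ over $\bar L_A$.

  The subgroup $S_0=S\cap Z$ acts trivially on the functions over $k$, and $S/S_0$ permutes the factors in \eqref{eq:product} freely.
  By Proposition \ref{prop:characteristic}, the order $d$ of $S_0$ is $1$ or a power of the characteristic.
  We have $w_j=v_j^d$, where the invariant function $v_j$ is defined like $w_j$, but with products over $S/S_0$.
  So an element $f=\sum_{j<n}a_jw_j$ of $\mathbb H_n(k)$ is the $d$-th power of the invariant function $h=\sum_{j<n}a_j^{1/d}v_j$.
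  We choose one factor in each $S$-orbit, and we let $g$ be equal to $h$ on the chosen factors and to $1$ on the others.
  Then $g$ is a unit modulo $w_n$, and $\prod_{s\in S}l_s(g)=h^d=f$.
\end{proof}

\section{The image of the geometric fixed point map}

In this section we prove part (i) of the main theorem, and we derive a consequence for extensions by tori.

We write $M(G)=\bigoplus_n\bMU_G^{2n}$ for the even part of the bordism ring, and we treat all cohomology theories as 2-periodic.
Then $M(G)=\pi_0^G(\bMUP)$ for the ultra-commutative ring spectrum $\bMUP$ of \cite[Example 6.1.53]{schwede:global}.
So these rings come with restrictions, transfers, and norms for subgroups of finite index,
subject to the double coset formulas \cite[Theorem 3.4.9, Remark 5.1.7]{schwede:global}.
For abelian $A$ we identify $\bMU_A^*=M(A)$ with $L_A$ by Hausmann's theorem \cite{hausmann}.

Inverting the Euler classes $e(V)$ of all $K$-representations with $V^K=0$ turns $\bMU_K^*$
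into the coefficient ring of the geometric fixed points.
These are the smash product of nonequivariant bordism with a weak product of copies of $\mZ\times BU$,
one for each nontrivial irreducible representation $U$; see \cite{tomDieck} and \cite{sinha}.
If $\lambda$ is the tautological line bundle over $\mC P^\infty$, with trivial $K$-action,
then on fixed points the Euler class $e(U\otimes\lambda)$ is the standard map from $\mC P^\infty$ to the copy of $\mZ\times BU$ for $U$.
Its coefficients are therefore the usual polynomial generators of the homology of this space. We obtain an isomorphism
\[ \bMU_K^*[e(V)^{-1}\ :\ V^K=0]\ \iso\ F(K)\ ,\qquad e(U\otimes\lambda)\ \longmapsto\ y_U(x)\ .\]
For a subgroup $K$ of $G$ we write $\Phi^K:M(G)\to F(K)$ for restriction to $K$ followed by localization.
The class $\Phi^K(e(V))$ is a unit if $V^K=0$, and it is zero otherwise.

\begin{thm}\label{thm:image}
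  For every compact Lie group $K$, the image of $\Phi^K:M(K)\to F(K)$ is $\Lambda(K)$.
\end{thm}
\begin{proof}
  We write $\bar M$ for the image, and $A=K/K'$.
  Let $\mP$ be the projective space of a complete complex $A$-universe, with tautological line bundle $\lambda$.
  A flag filters $\mP$ with representation spheres as subquotients.
  Hence the even $\bMU_K$-cohomology of $\mP$ is the ring of functions of the $A$-equivariant formal group law
  classified by the inflation map $L_A\to M(K)$.
  The classes $y(V)=e(V\otimes\lambda)$ satisfy conditions (a) and (b) of Definition \ref{def:law}.

  If $U$ is irreducible of dimension at least two, then the $K$-manifold $\mP(U\oplus\mC)$ has exactly one fixed point,
  with tangent space $U$. The fixed point formula gives
  \begin{equation}\label{eq:inverse}
    \Phi^K[\mP(U\oplus\mC)]\ =\ e_U^{-1}\ .
  \end{equation}
  So all values $e_{U\otimes\chi}$ of $y(U)$ are units in $\bar M$, and (c) holds over $\bar M$.
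  We obtain a regular primitive $K$-law over $\bar M$ that becomes the tautological one over $F(K)$.
  This proves that $\Lambda(K)\subset\bar M$.

  For the converse we construct a second system of Thom classes.
  Since $P$ is flat over $L_A$, the functor $E^*(-)=P\otimes_{L_A}\bMU_A^*(-)$ is a multiplicative cohomology theory on finite $A$-complexes.
  The function $g_U$ assigns to each $A$-line bundle $\mu$ a class $g_U(\mu)$ in $E^0$ of the base.
  By \cite{CGK:universality}, the $\bMU_A$-homology of the equivariant classifying space for bundles of rank $n$
  is the $n$-th symmetric power of the free module $\bMU^A_*(\mP)$, and its cohomology is the dual.
  Hence $g_U$ extends to a natural characteristic class of $A$-vector bundles
  that takes a sum of line bundles $\mu_i$ to $\prod_i g_U(\mu_i)$.

  Let $\xi$ be a $K$-vector bundle over a closed $K$-manifold $B$, and let $t(\xi)$ be its Thom class.
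  Over $B^{K'}$ we have the $A$-vector bundles $\xi^{K'}$ and $\Hom_{K'}(U,\xi)$;
  the latter is zero for almost all $U\in\cI$. We define
  \[ t'(\xi)\ =\ t(\xi^{K'})\cdot{\prod}_{U\in\cI}\ g_U(\Hom_{K'}(U,\xi))\ \in\ \tilde E^0(\Th(\xi)^{K'})\ .\]
  For a representation $V$, the class $t'(V)$ generates the free $P$-module $\tilde E^0(S^{V^{K'}})$, because the $g_U$ are units.

  Every class $z\in\bMU_K^{2n}$ is represented by a $K$-map $f:S^V\to\Th(\xi)$,
  for a representation $V$ and a bundle $\xi$ over a Grassmannian; so $f^*(t(\xi))=z\cdot t(V)$.
  We define $z'\in P$ by
  \[ (f^{K'})^*(t'(\xi))\ =\ z'\cdot t'(V)\ .\]
  We claim that $\nu(\Phi^K(z))=z'$ in $P[e^{-1}]$.

  To see this, we restrict both equations to $K$-fixed points and invert the Euler classes.
  On a finite complex $Y$ with trivial action, the two theories become $F(K)\otimes_L\bMU^*(Y)$ and $P[e^{-1}]\otimes_L\bMU^*(Y)$.
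  It suffices to show that $\nu\otimes\mathrm{id}$ takes the restriction of $t(\xi)$ to the restriction of $t'(\xi)$, for all $\xi$;
  for then the same holds for $V$, and the restriction of $t'(V)$ is a generator.
  By the nonequivariant splitting principle we may assume that over $B^K$, the bundle $\xi$ is the sum of $\xi^K$
  and of bundles $W\otimes\mu$, where $W$ is nontrivial and irreducible and $\mu$ is a line bundle with trivial action.
  The restriction of $t(\xi)$ is $t(\xi^K)$ times the product of the classes $y_W(e(\mu))$.
  If $W$ is a character, then $W\otimes\mu$ contributes the same factor to $t'(\xi)$.
  Otherwise $W=U\otimes\chi$ for a unique $U\in\cI$. For $U_1\in\cI$, the multiplicity of a character $\psi$
  in $\Hom_{K'}(U_1,W)$ is the dimension of $\Hom_K(U_1\otimes\psi,W)$.
  So this $A$-representation vanishes for $U_1\neq U$, and it is $\bigoplus_{s\in S_U}\chi s$ for $U_1=U$.
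  The contribution of $W\otimes\mu$ to $t'(\xi)$ is therefore
  \[ {\prod}_{s\in S_U}\ g_U(\chi s\otimes\mu)\ =\ \nu(y_W)(e(\mu))\ .\]
  This proves the claim.

  Now we write $\Phi^K(z)=a/e$, with $a\in\Lambda(K)$ and $e$ a product of Euler classes of nontrivial characters.
  The claim shows that $\nu(a)\in e\cdot\bar P$. Proposition \ref{prop:flat} implies that $a\in e\cdot\Lambda(K)$,
  so $\Phi^K(z)\in\Lambda(K)$.
\end{proof}

\begin{eg}
  If $K$ is perfect, then $\Lambda(K)=F(K)$, and the geometric fixed point map is surjective.
  For $K=U(m)$, all stabilizers $S_U$ are trivial, and $\bar L_A=L_{U(1)}$.
  So the image is a localized polynomial ring over $L_{U(1)}$,
  with one series of variables for each nontrivial irreducible representation of $SU(m)$.
\end{eg}

\begin{prop}\label{prop:cotoral}
  Let $K$ be a normal subgroup of $\tilde K$ such that $\tilde K/K$ is a torus.
  Then there is a surjective ring homomorphism $\pi:\Lambda(\tilde K)\to\Lambda(K)$ with $\pi\circ\Phi^{\tilde K}=\Phi^K$ on $M(\tilde K)$.
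\end{prop}
\begin{proof}
  An invariant complement to the Lie algebra of $K$ in that of $\tilde K$ is a trivial representation.
  So $\tilde K=K\cdot C$, where $C$ is the identity component of the center of $\tilde K$.
  Thus $K$ and $\tilde K$ have the same commutator subgroup,
  and the irreducible $K$-representations are precisely the restrictions of the irreducible $\tilde K$-representations.

  Pulling back to $K\times C$ and passing to the Borel construction for $C$ gives a ring homomorphism
  from $M(\tilde K)$ to the domain $F(K)[[x_1,\dots,x_r]]$, with constant term $\Phi^K$.
  Let $U$ be a nontrivial irreducible $\tilde K$-representation on which $C$ acts through $\omega$.
  Its Euler class maps to $y_{U|K}(e(\omega))$, which is nonzero because $U|_K$ or $\omega$ is nontrivial.
  Every class in the kernel of $\Phi^{\tilde K}$ is annihilated by a product of such Euler classes,
  so it lies in the kernel of $\Phi^K$. Together with Theorem \ref{thm:image}, this defines $\pi$.

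  The generators of $\Lambda(K)$ listed in Construction \ref{con:Lambda} all come from $M(\tilde K)$.
  Indeed, the restriction map $L_{\tilde K/K'}\to L_{K/K'}$ is surjective, by evenness and the Gysin sequence.
  The inverses $e_U^{-1}$ lift by \eqref{eq:inverse}, applied to an extension $\tilde U$ of $U$.
  Finally, a flag for $\tilde K$ restricts to a flag for $K$, and the coefficients of $y(\tilde U)$ restrict to those of $y(U)$.
\end{proof}

\section{The universal property}\label{sec:universal}

In this section we prove parts (ii) and (iii) of the main theorem.
We first show that $M(G)$ contains enough classes to control each of the rings $\Lambda(K)$.
The passage from $G$ to the normalizer of $K$ uses transfers, and the passage from there to $K$ uses norms.

The map $\Phi^J$ annihilates transfers from proper subgroups of $J$.
So for subgroups $J$ and $N$ of $G$, the double coset formula becomes
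\begin{equation}\label{eq:transfer}
  \Phi^J(\tr_N^G(z))\ =\ {\sum}_{Y}\ \chi(Y)\cdot g_\star(\Phi^{J^g}(z))\ .
\end{equation}
The sum runs over the finitely many components $Y$ of $(G/N)^J$; here $\chi(Y)$ is the Euler characteristic,
$gN$ is a chosen point of $Y$, and $g_\star:F(J^g)\to F(J)$ is conjugation.

\begin{prop}\label{prop:transfer}
  Let $K$ and $J$ be subgroups of $G$, and let $N$ be the normalizer of $K$.
  There is an $N$-representation $V$ with $V^K=0$ such that for all $z\in M(N)$,
  \[ \Phi^K(\tr_N^G(e(V)\cdot z))\ =\ \Phi^K(e(V))\cdot\Phi^K(z)\ ,\]
  and such that $\Phi^J(\tr_N^G(e(V)\cdot z))=0$ unless a conjugate of $J$ contains $K$.
\end{prop}
\begin{proof}
  Suppose that $Q$ is a subgroup of $N$ that does not contain $K$. Then $K$ acts nontrivially on $N/Q$,
  and hence on some irreducible summand $V_Q$ of $L^2(N/Q)$.
  This summand has nonzero $Q$-fixed vectors, and $V_Q^K=0$ because $K$ is normal.
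  We let $V$ be the sum of the representations $V_Q$, where $Q$ runs through those of the groups $K^g$ and $J^g$
  in the formulas \eqref{eq:transfer} for $K$ and $J$ that do not contain $K$.
  Then $e(V)$ annihilates all corresponding summands, which proves the second claim.

  If $K^g$ contains $K$, then $K^g=K$, and so $gN=N$.
  This coset is an isolated point of $(G/N)^K$ because $N$ contains the centralizer of $K$.
  It contributes the only remaining summand of the formula for $K$.
\end{proof}

\begin{prop}\label{prop:norm}
  Let $K$ be a normal subgroup of $N$, and let $B\subset\Lambda(K)$ be the image of $\Phi^K:M(N)\to\Lambda(K)$.
  Then $\Lambda(K)$ is integral over $B$. Two homomorphisms from $\Lambda(K)$ to a field that agree on $B$ are conjugate under $N$.
\end{prop}
\begin{proof}
  We let $\tilde K$ and $N_1$ be the preimages in $N$ of a maximal torus of $N/K$ and of its normalizer.
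  The manifold $N/N_1$ is connected, has Euler characteristic $1$, and is fixed by $K$.
  So $\Phi^K\circ\tr_{N_1}^N=\Phi^K$ by \eqref{eq:transfer}, and $B$ is also the image of $M(N_1)$.

  The group $\Gamma=N_1/\tilde K$ is finite. We claim that for all $z_0,\dots,z_r\in M(\tilde K)$, the coefficients of
  \begin{equation}\label{eq:norm}
    {\prod}_{\gamma\in\Gamma}\ (t_0\cdot\gamma z_0+\dots+t_r\cdot\gamma z_r)\ \in\ M(\tilde K)[t_0,\dots,t_r]
  \end{equation}
  are restricted from $N_1$. Each coefficient is a sum of products $m_\alpha=\prod_\gamma\gamma z_{\alpha(\gamma)}$,
  indexed by a $\Gamma$-invariant set of functions $\alpha:\Gamma\to\{0,\dots,r\}$.
  If $\Delta$ is the stabilizer of $\alpha$, then $m_\alpha=\prod_{\delta\in\Delta}\delta u$ for some $u\in M(\tilde K)$.
  So $m_\alpha$ is the restriction of the norm of $u$ to the preimage of $\Delta$.
  The sum over the orbit of $\alpha$ is the restriction of the transfer of this norm to $N_1$. This proves the claim.

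  By Proposition \ref{prop:cotoral}, the $\Gamma$-equivariant map $\Phi^K:M(\tilde K)\to\Lambda(K)$ is surjective.
  So for all $z_i\in\Lambda(K)$, the polynomial \eqref{eq:norm} has coefficients in $B$.
  The case $r=1$ and $z_0=1$ shows that $z_1$ is integral over $B$.
  If $f$ and $f'$ agree on $B$, we take $z_0=1$ and use unique factorization of polynomials.
  This provides $\gamma\in\Gamma$ with $f'(z_i)=f(\gamma z_i)$ for all $i$.
  Since $\Gamma$ is finite and $z_1,\dots,z_r$ are arbitrary, one element $\gamma$ works on all of $\Lambda(K)$.
\end{proof}

\begin{thm}\label{thm:integral}
  Let $G$ be a compact Lie group.
  \begin{enumerate}[\em (i)]
  \item For every subgroup $H$ of $G$, the ring $M(H)$ is integral over $M(G)$.
  \item Every homomorphism from $M(G)$ to an algebraically closed field factors through $\Phi^K:M(G)\to F(K)$ for some subgroup $K$.
  \end{enumerate}
\end{thm}
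\begin{proof}
  Descending chains of compact Lie groups are finite, so we may assume both statements for all proper subgroups of $G$.

  (i) Suppose that the statement fails for $H$, which is then a proper subgroup.
  By the valuative criterion for integrality, there are a homomorphism $f:M(H)\to k$ to an algebraically closed field
  and a valuation ring $\cO$ of $k$ that contains the image of $M(G)$, but not that of $M(H)$.
  The subring generated by $\cO$ and $f(M(H))$ is a larger valuation ring.
  We replace $k$ by its residue field, which is again algebraically closed, and $\cO$ by its image there.
  After this change, $\cO\ne k$, and the ring $k$ is generated by $\cO$ and $f(M(H))$.

  By (ii) for $H$, we have $f=\tilde f\circ\Phi^K$ for a subgroup $K$ of $H$ and a homomorphism $\tilde f:F(K)\to k$.
  Let $N$ be the normalizer of $K$ in $G$, and let $\cO_1$ be the $\cO$-span of $\tilde f(\Phi^K(M(N)))$.
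  This is a subring of $k$ containing $\cO$, and hence a valuation ring.
  By Proposition \ref{prop:transfer}, the nonzero element $c=\tilde f(\Phi^K(e(V)))$ satisfies $c\cdot\cO_1\subset\cO$.
  Thus $\cO_1\neq k$. On the other hand, $\cO_1$ is integrally closed,
  so it contains $\tilde f(\Lambda(K))$ by Proposition \ref{prop:norm}.
  It then contains $f(M(H))$ by Theorem \ref{thm:image}, which forces $\cO_1=k$. This is a contradiction.

  (ii) Let $f:M(G)\to k$ be given. If $f(e(V))\neq0$ whenever $V^G=0$, then $f$ factors through the localization $F(G)$.
  Otherwise we choose $V$ with $V^G=0$ and $f(e(V))=0$.
  The unit sphere $S(V)$ is a finite $G$-CW-complex; we let $H_1,\dots,H_r$ represent its isotropy groups, which are proper subgroups.
  A class in $M(G)$ that restricts to zero on all $H_i$ vanishes on every orbit in $S(V)$, so it is nilpotent in $\bMU_G^*(S(V))$.
  By the Gysin sequence, a power of the class is divisible by $e(V)$.
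  The prime ideal $\ker(f)$ thus contains the intersection of the kernels of the restrictions to the $H_i$, and hence one of these kernels.
  By (i), the homomorphism $f$ extends to $M(H_i)$, and the inductive hypothesis applies.
\end{proof}

\begin{rk}\label{rk:odd}
  By part (ii), a class in $M(G)$ that is annihilated by all maps $\Phi^K$ is nilpotent.
  This applies to the square of every class of odd degree, because the geometric fixed point rings are even.
  So part (i) also holds for the full rings $\bMU_H^*$ and $\bMU_G^*$.
  Moreover, restriction identifies the homomorphisms from $\bMU_G^*$ to a domain with those from $M(G)$.
\end{rk}

A regular primitive $K$-law over $k$ is classified by a homomorphism $\Lambda(K)\to k$.
Theorem \ref{thm:image} lets us compose it with $\Phi^K:M(G)\to\Lambda(K)$, and conjugate laws yield the same composite.

\begin{thm}\label{thm:universal}
  Let $G$ be a compact Lie group and $k$ an absolutely integrally closed domain.
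  This construction is a bijection from the set of $G$-equivariant formal group laws over $k$ to the set of ring homomorphisms $\bMU_G^*\to k$.
\end{thm}
\begin{proof}
  The fraction field $k'$ of $k$ is algebraically closed, and $k$ is integrally closed in it.
  By Theorem \ref{thm:integral} (ii), every homomorphism $M(G)\to k$ has the form $f\circ\Phi^K$ for some $f:F(K)\to k'$.
  The ring $\Lambda(K)=\Phi^K(M(K))$ is integral over $M(G)$, so $f(\Lambda(K))\subset k$.
  Since $f$ takes Euler classes of nontrivial characters to nonzero elements, it classifies a regular law over $k$.
  This proves surjectivity.

  For injectivity we consider $f:F(K)\to k'$ and $f':F(J)\to k'$ such that $f\circ\Phi^K=f'\circ\Phi^J$ on $M(G)$.
  We choose $V$ as in Proposition \ref{prop:transfer}. The class $\tr_N^G(e(V))$ has nonzero image under $f\circ\Phi^K$,
  so a conjugate of $J$ contains $K$. By symmetry, $J$ and $K$ are conjugate, and we may assume that $J=K$.
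  The same proposition now gives
  \[ f(\Phi^K(e(V)))\cdot f(\Phi^K(z))\ =\ f'(\Phi^K(e(V)))\cdot f'(\Phi^K(z)) \]
  for all $z\in M(N)$. The case $z=1$ shows that the first factors are equal, and they are nonzero.
  So $f$ and $f'$ agree on $\Phi^K(M(N))$, and they are conjugate by Proposition \ref{prop:norm}.
\end{proof}

Over an algebraically closed field, a point of $\bMU_G^*$ is thus given, uniquely up to conjugacy, by a subgroup $K$,
a formal group law, and an invertible power series for each nontrivial irreducible $K$-representation.
The maps $\Spec\Lambda(K)\to\Spec M(G)$ are integral, hence closed.
So to describe the closure of a point, it remains to say what happens to a primitive law when some Euler classes become zero.

\begin{prop}\label{prop:reduction}
  Let $\phi:\Lambda(K)\to k$ be a homomorphism to an algebraically closed field.
  Let $Z$ be the group of characters of $K$ with $\phi(e_\chi)=0$, and let $H$ be the intersection of their kernels.
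  There is a unique homomorphism $\bar\phi:F(H)\to k$ that agrees with $\phi$ on $L$ and satisfies
  \[ \bar\phi(y_W(x))^{\dim U/\dim W}\ =\ \phi(y_U(x)) \]
  whenever $U$ is an irreducible $K$-representation and $W$ is an irreducible summand of $U|_H$.
  It is invariant under conjugation by $K$, and $\phi\circ\Phi^K=\bar\phi\circ\Phi^H$ on $M(K)$.
\end{prop}
\begin{proof}
  By Clifford theory, $U|_H$ is $m$ times a sum of $t$ distinct conjugates of $W$, for some $m$ and $t$.
  The algebra $\End_H(U)$ has dimension $m^2t$, and it is the sum of those $\chi\in Z$ that satisfy $U\otimes\chi\iso U$.
  These form a finite subgroup of $Z$. By Proposition \ref{prop:characteristic},
  the exponent $\dim U/\dim W=mt$ is therefore $1$ or a power of the characteristic of $k$. This proves uniqueness.

  By Theorem \ref{thm:integral}, we have $\phi\circ\Phi^K=\psi\circ\Phi^J$ for a subgroup $J$ of $K$ and some $\psi:F(J)\to k$.
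  Evaluation on Euler classes shows that the irreducible $K$-representations with nonzero $J$-fixed vectors are precisely the characters in $Z$.
  So $J\leq H$, and $H$ acts trivially on $L^2(K/J)$. Hence $J=H$.

  Let $K_1$ be the stabilizer of $\psi$ in $K$. It has finite index, and it is normal because it contains $H$ and $K/H$ is abelian.
  By Theorem \ref{thm:universal} for $K_1$, the homomorphisms $\psi\circ g_\star\circ\Phi^H:M(K_1)\to k$ for $g\in K/K_1$
  are pairwise distinct, and hence linearly independent.
  Their sum is $\psi\circ\Phi^H\circ\tr_{K_1}^K=\phi\circ\Phi^K\circ\tr_{K_1}^K$, by \eqref{eq:transfer}.
  Since this is nonzero, $K_1=K$. So $\psi$ takes the same value on all conjugates of $y_W(x)$,
  and $\bar\phi=\psi$ has the required properties.
\end{proof}

We call $(H,\bar\phi)$ the {\em reduction} of $\phi$. It is given by the algebraic recipe in the statement.

\begin{cor}\label{cor:components}
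  The minimal prime ideals of $\bMU_G^*$ are the kernels of the maps $\Phi^K$ for subgroups $K$ with finite Weyl group.
  Two such kernels agree only if the subgroups are conjugate.
\end{cor}
\begin{proof}
  We work in $M(G)$ and write $\fp_K$ for the kernel of $\Phi^K$. Every prime contains some $\fp_K$, by Theorem \ref{thm:integral}.
  If the Weyl group of $K$ is infinite, then it contains a circle $\tilde K/K$, and $\fp_{\tilde K}\subset\fp_K$ by Proposition \ref{prop:cotoral}.
  So every prime contains $\fp_K$ for some $K$ with finite Weyl group.

  Now suppose that $\fp_K\subset\fp_J$, and embed $F(J)$ into an algebraically closed field $k$.
  By integrality, the resulting map $M(G)\to k$ factors through a homomorphism $\phi:\Lambda(K)\to k$.
  If $(H,\bar\phi)$ is its reduction, then $H$ is conjugate to $J$ by Theorem \ref{thm:universal},
  and $K/H$ is a torus by Proposition \ref{prop:characteristic}. If $J$ has finite Weyl group, then $H=K$.
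\end{proof}

\begin{eg}\label{eg:unitary}
  We consider $G=U(m)$ for $m\geq2$. There are infinitely many conjugacy classes of subgroups with finite Weyl group,
  for example the products of $U(m-2)$ with the preimages in $U(2)$ of the dihedral subgroups of $PU(2)$.
  Let $d$ be the codimension of the $K$-fixed subspace of $\mC^m$.
  The map $\Phi^K$ takes Schwede's Chern class $c_j^{(m)}$ to a unit for $j=d$, and to zero for $j>d$, see \cite{schwede:chern}.
  So the augmentation ideal cuts out the points whose subgroup is trivial.
  By Proposition \ref{prop:reduction}, the component for $K$ can only contain such a point if $K$ is abelian.
  The only abelian subgroups of $U(m)$ with finite Weyl group are the maximal tori.
  Thus exactly one irreducible component meets the vanishing locus of the Chern classes.
\end{eg}

\section{An algebraic model up to \texorpdfstring{$F$}{F}-isomorphism}

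In this section we assemble the rings $\Lambda(K)$ into one ring, and we prove part (iv) of the main theorem.

For a $K$-representation $V$ with $V^K=0$, we let $F_V(K)$ be the $L$-subalgebra of $F(K)$ generated by
the classes $b_{U,i}$ and $b_{U,0}^{-1}$ for the irreducible summands $U$ of $V$.
If $H$ is a subgroup of $K$ with $V^H=0$, then $y_U(x)\mapsto y_{U|H}(x)$ defines an $L$-algebra homomorphism $\rho_H:F_V(K)\to F(H)$.

\begin{defn}\label{def:C}
  We let $C(G)$ be the ring of those families $z=(z_K)\in\prod_{K\leq G}\Lambda(K)$ that satisfy the following conditions.
  \begin{enumerate}[(a)]
  \item (Invariance) We have $g_\star(z_{K^g})=z_K$ for all $g\in G$ and all $K$.
  \item (Continuity) For every $K$ there is a $K$-representation $V$ with $V^K=0$ such that $z_K\in F_V(K)$,
    and such that $z_H=\rho_H(z_K)$ for all $H\leq K$ with $V^H=0$.
  \item (Reduction) For every homomorphism $\phi$ from $\Lambda(K)$ to an algebraically closed field,
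    with reduction $(H,\bar\phi)$, we have $\phi(z_K)=\bar\phi(z_H)$.
  \end{enumerate}
\end{defn}

Condition (b) is preserved when $V$ is enlarged, so $C(G)$ is indeed a ring. For finite groups, (b) holds automatically.

The geometric fixed points of a class $z\in M(G)$ form such a family.
Condition (a) is clear, and (c) is Proposition \ref{prop:reduction}.
For (b) we observe that the coefficients of $y_U(x)$ are defined in $M(K)$.
So $\Phi^K(z)\in F_V(K)$ has a preferred lift to $M(K)[e(V)^{-1}]$, whose image under $\Phi^H$ is $\rho_H(\Phi^K(z))$.
This lift has the same image in $F(K)$ as $z$, so it equals the restriction of $z$ once $V$ is large enough.
We obtain a ring homomorphism
\[ \kappa\ :\ M(G)\ \to\ C(G)\ ,\]
which we extend by zero to the classes of odd degree.

\begin{thm}\label{thm:F-iso}
  For every compact Lie group $G$, the kernel of $\kappa:\bMU_G^*\to C(G)$ consists of nilpotent elements.
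  For every $z\in C(G)$, some positive multiple and some positive power of $z$ lie in the image of $\kappa$.
\end{thm}
\begin{proof}
  The first claim is Remark \ref{rk:odd}. We will repeatedly use the following consequence of (a) and (b).
  \begin{itemize}
  \item[$(*)$] If $z\in C(G)$ and $z_K=0$, then there are proper subgroups $K_1,\dots,K_r$ of $K$ such that
    $z_H=0$ for every $H\leq K$ that is not subconjugate to some $K_i$.
  \end{itemize}
  Indeed, we can take representatives of the isotropy groups of $S(V)$, for $V$ as in (b).
  We write $I_K$ for the ideal of families that vanish at all subgroups of $K$; in particular, $I_G=0$.

  {\em Step 1: $C(G)$ is integral over $M(G)$.}
  Given $z$, we show by induction on $K$ that there is a monic polynomial $Q$ over $M(G)$ with $Q(z)\in I_K$.
  By Theorems \ref{thm:image} and \ref{thm:integral}, some monic polynomial $Q_0$ satisfies $Q_0(z)_K=0$.
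  We apply $(*)$ to $Q_0(z)$, and we multiply $Q_0$ by the polynomials for the groups $K_i$.

  {\em Step 2: $\kappa$ is a universal homeomorphism on spectra.}
  Let $\psi:C(G)\to k$ be a homomorphism to an algebraically closed field, and let $K$ be minimal with $\psi(I_K)=0$.
  If $z_K=0$, then $z\cdot I_{K_1}\cdots I_{K_r}\subset I_K$ by $(*)$, so $\psi(z)=0$ by minimality.
  Thus $\psi$ factors through the image of $C(G)$ in $\Lambda(K)$, and by integrality it extends to a homomorphism $\phi:\Lambda(K)\to k$.
  Condition (c) gives $\psi(z)=\bar\phi(z_H)$ for all $z$.
  So every $k$-point of $C(G)$ is evaluation at a $G$-equivariant formal group law.
  By Theorem \ref{thm:universal}, the map $\kappa$ is bijective on $k$-points. Together with Step 1, this proves the claim.

  {\em Step 3: multiples.}
  We say that $z$ is supported on a finite set $\cS$ of subgroups if $z_H=0$ unless $H$ is subconjugate to a member of $\cS$.
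  Initially we take $\cS=\{G\}$. We may always discard members that are subconjugate to other members.
  We then choose $K\in\cS$, and we modify $z$ so that $z_K=0$.

  If the Weyl group $W$ of $K$ is infinite, it contains a circle $\tilde K/K$.
  The group $\tilde K$ is not subconjugate to a member of $\cS$, so $z_{\tilde K}=0$.
  We choose an embedding $\psi$ of $F(K)$ into an algebraically closed field.
  With $\pi$ as in Proposition \ref{prop:cotoral}, the reduction of $\psi\circ\pi$ is $(K,\psi)$,
  by Theorem \ref{thm:universal} and Proposition \ref{prop:reduction}.
  So (c) shows that $z_K=0$ already.
  If $W$ is finite, we use Theorem \ref{thm:image} to choose $u\in M(K)$ with $\Phi^K(u)=z_K$.
  We replace $z$ by $|W|\cdot z-\kappa(\tr_K^G(u))$.
  By \eqref{eq:transfer} and (a), this family is supported on $\cS$ and vanishes at $K$.

  In both cases, $(*)$ lets us replace the member $K$ of $\cS$ by finitely many proper subgroups.
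  Since descending chains of subgroups are finite, the process ends with $\cS$ empty and $z=0$.
  So a positive multiple of the original family lies in the image.

  {\em Step 4: powers.}
  We write $\bar M$ for the image of $\kappa$. Let $p$ be a prime.
  By Steps 2 and 3, the inclusion $\bar M_{(p)}\subset C(G)_{(p)}$ is a universal homeomorphism on spectra,
  and it becomes an isomorphism after inverting $p$.
  For such a ring map, every element of the target has a $p^j$-th power in the image, for some $j$ \cite[Tag 0CNF]{stacks}.
  The $\bar M$-module $\bar M[z]$ is finitely generated by Step 1, so $\bar M[z]/\bar M$ is annihilated by a positive integer $n$, by Step 3.
  We let $N$ be the product of the exponents $p^j$ for $z$, taken over the primes dividing $n$.
  The class of $z^N$ in $\bar M[z]/\bar M$ vanishes after localization at each of these primes. Hence $z^N\in\bar M$.
\end{proof}

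\end{document}
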